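\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\n}{\mathbf n}
\newcommand{\e}{\mathbf e}
\newcommand{\Gb}{\overline G}
\newcommand{\Pc}{\mathbf P}
\newcommand{\Ec}{\mathbf E}
\newcommand{\Mc}{\mathbf M}
\newcommand{\Cl}{\mathcal C}
\newcommand{\one}{\mathbf 1}
\newcommand{\lr}{\leftrightarrow}

\title{A scale-invariant Simon inequality and the regularity of the three-dimensional Ising model at all scales}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, for the nearest-neighbour Ising model on $\Z^d$ with $d\ge3$, Simon's inequality remains true when the lattice spacing is replaced by an arbitrary length $r$, with a constant that does not depend on $r$. It follows that the critical two-point function is doubling at every scale and satisfies a Harnack inequality in arbitrary domains. In dimension three we deduce the following, without assuming that any critical exponent exists. The critical two-point function is at least $c|x|^{-3/2}(\log|x|)^{-1/2}$. The correlation length is at most $(\beta_c-\beta)^{-1}$ up to logarithms, so that $\nu\le1$. The critical FK-Ising model crosses long boxes in the hard direction with probability bounded below, even with free boundary conditions.
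\end{abstract}

\section{Introduction}

Fix $d\ge3$. For a finite subgraph $H$ of $\Z^d$ and $\beta>0$, the Ising model on $H$ is the probability measure on spins $\sigma_x\in\{\pm1\}$, indexed by the vertices of $H$, with weights proportional to $\exp(\beta\sum_{xy\in E(H)}\sigma_x\sigma_y)$. We write $G_H(x,y)$ for the expectation of $\sigma_x\sigma_y$. By Griffiths' inequality, $G_H$ increases with $H$, and we call $G=G_{\Z^d}$ its limit.

Distances are measured in the supremum norm $|\cdot|$. The box of radius $r$ around $x$ is $\Lambda_r(x)$, and $\Lambda_r=\Lambda_r(0)$. For $r\ge1$, set
\begin{equation}
G(r):=G(0,\lfloor r\rfloor\e_1),\qquad \chi_r:=\sum_{x\in\Lambda_r}G(0,x),\qquad \Gb(r):=\frac{\chi_r}{r^d}.
\end{equation}
The susceptibility $\chi:=\lim_r\chi_r$ is finite if and only if $\beta<\beta_c$. The correlation length $\xi=\xi(\beta)$ is defined by $\xi^{-1}:=-\lim_n\frac1n\log G(n)$, and $\xi(\beta_c)=\infty$.

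The infrared bound \cite{FSS} and Simon's inequality \cite{Sim} show that, at $\beta_c$,
\begin{equation}\label{eq:classical}
\frac{c}{|x|^{d-1}}\le G(0,x)\le\frac{C}{|x|^{d-2}}.
\end{equation}
One expects $G(n)=n^{-(d-2+\eta)+o(1)}$ at $\beta_c$, and $\xi=(\beta_c-\beta)^{-\nu+o(1)}$. When $d=3$, the predicted values are $\eta\approx0.036$ and $\nu\approx0.630$ \cite{KPSV}.

For $d\ge4$, Duminil-Copin and Panis \cite{DCP} proved that the upper bound in \eqref{eq:classical} is sharp, up to a constant if $d\ge5$ and up to a logarithm if $d=4$. They deduced that $\nu=1/2$, and Panis \cite{Pan} extended their near-critical bounds to a magnetic field. For $d=3$, the inequality of \cite{DCP} gives $\eta\le1/2$ \emph{provided that $\eta$ exists}. It does not improve \eqref{eq:classical} at any given point.

The obstacle is the comparison of two large scales. Simon's inequality and its refinements \cite{Lie,DCP} cut a path at a single site. Outside the mean-field regime, this loses a power of the distance. As a consequence, these inequalities do not prevent $G(n)$ from staying of order $1/n$ up to some scale $N$ and then dropping by a power of $N$ over a short range of scales. Aizenman and Duminil-Copin \cite[Section~5]{ADC} met this difficulty in their proof of marginal triviality. They worked around it by showing that a positive proportion of the scales are \emph{regular}. To our knowledge, it was not known in dimension three that $G(2n)\ge cG(n)$ for all $n$ at $\beta_c$. A related near-critical question, the non-degeneracy of the two-point function at the scale $\xi$, goes back to Glimm and Jaffe. They approached it through a conjectured sign for the six-point vertex function, see \cite[Chapter~17]{GJ}.

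In this paper we remove the loss in Simon's inequality and show that every scale is regular. We then draw several consequences for the three-dimensional model.

Throughout, $\beta\in[\beta_c/2,\beta_c]$. The constants $c,C>0$ depend only on $d$ unless stated otherwise, and $\asymp$ means equality up to such constants. We use two consequences of reflection positivity. The first is the Messager--Miracle-Sol\'e (MMS) inequalities \cite{MMS}: $G(n)$ is non-increasing, and $G(|x|_1)\le G(0,x)\le G(|x|)$. The second is the sliding-scale infrared bound \cite[Theorem~5.6]{ADC}:
\begin{equation}\label{eq:sliding}
\chi_R\le C(R/r)^2\chi_r\qquad\text{for }1\le r\le R.
\end{equation}
The MMS inequalities give $G(R)\le C\Gb(R)$, and therefore
\begin{equation}\label{eq:upper}
G(0,x)\le C\Big(\frac r{|x|}\Big)^{d-2}\Gb(r)\qquad\text{for }1\le r\le|x|.
\end{equation}

\subsection{The main theorem: Simon's inequality at scale $r$}

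Simon's inequality states that $G(a,b)\le\sum_{y\in S}G(a,y)G(y,b)$ when $S$ separates $a$ from $b$. Our main result allows one to thicken $S$ to any width $r$ and to divide by $\chi_r$.

\begin{Thm}\label{thm:simon}
Let $d\ge3$. There exist $\kappa,C>0$ such that the following holds for all $\beta\in[\beta_c/2,\beta_c]$ and all integers $r\ge1$. Let $H$ be $\Z^d$ or a finite subgraph of it, and let $S$ be a finite set which meets every path of $H$ from $a$ to $b$. Assume that $H$ contains all edges within distance $\kappa r$ of $S$, and that $\mathrm{dist}(b,S)>\kappa r$. Then
\begin{equation}\label{eq:simon}
G_H(a,b)\le\frac{C}{\chi_r}\sum_{y:\ \mathrm{dist}(y,S)\le3r}G_H(a,y)\max_{z\in\Lambda_{4r}(y)}G_H(z,b).
\end{equation}
\end{Thm}

The normalisation is the natural one. The right-hand side of \eqref{eq:simon} is what Simon's inequality would give for a model whose spins are averages over boxes of size $r$, rescaled to have unit variance.

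Let us describe the proof, which is given in Section~\ref{sec:proof}. In the random current representation, $G_H(a,b)$ is a sum over paths from $a$ to $b$, called backbones. We show that when the backbone visits a box of size $r$, its cluster in a double current has on average at least $c\chi_r$ sites there. In other words, the backbone cannot cross the box as a thin filament.

We argue by induction on the scale. A backbone crossing a box of size $R$ visits $M\asymp R/r$ boxes of size $r$. By induction, each of them offers a way to end the path inside the large box. These options overlap, but we show that the overlap costs only a factor $M^{2/d}$. This holds as long as the explored path has a small cluster and does not screen the large box. The failure of either condition is controlled by the very quantity that we want to bound from below. The gain $M^{1-2/d}$ closes the induction.

Theorem~\ref{thm:simon} gives a lower bound to match \eqref{eq:upper}.

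\begin{Thm}[Regularity at all scales]\label{thm:regular}
Let $d\ge3$. For all $\beta\in[\beta_c/2,\beta_c]$ and all integers $1\le r\le R$,
\begin{equation}\label{eq:lower}
G(R)\ge c\,e^{-CR/\xi}\Big(\frac rR\Big)^{d-1}\Gb(r).
\end{equation}
Consequently, if $R\le\xi$, and in particular for all $R$ when $\beta=\beta_c$, one has $G(R)\asymp\Gb(R)$ and
\begin{equation}\label{eq:ratio}
c\Big(\frac rR\Big)^{d-1}\le\frac{G(R)}{G(r)}\le C\Big(\frac rR\Big)^{d-2}.
\end{equation}
\end{Thm}

\begin{proof}
We may assume that $\kappa$ is an integer. Let $N:=(\kappa+7)R$ and $n\ge4N$. Apply Theorem~\ref{thm:simon} with $a=0$, $b=n\e_1$ and $S=\{y:|y|=2N\}$. The sum has at most $CrR^{d-1}$ terms, and in each of them $|y|\ge R$ and $|z|\le3N$. By the MMS inequalities,
\[
G(n)\le\theta\,G(n-3N),\qquad\text{where }\theta:=C\,\frac{rR^{d-1}G(R)}{\chi_r}.
\]
Iterating gives $e^{-3N/\xi}\le\theta$, which is \eqref{eq:lower}. The other claims follow from \eqref{eq:lower} and \eqref{eq:upper}.
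\end{proof}

\begin{Rem}
At $\beta_c$, Theorem~\ref{thm:regular} gives $\chi_{\varepsilon n}\le C\varepsilon\chi_n$ for $1/n\le\varepsilon\le1$. Thus a fraction at most $C\varepsilon$ of the variance of the magnetisation of $\Lambda_n$ comes from pairs at distance less than $\varepsilon n$. No subsequential scaling limit of the normalised spin field can therefore have a white noise component.
\end{Rem}

\subsection{Applications}

We give the proofs of the applications here. Two of them use Lemmas~\ref{lem:moments} and~\ref{lem:finite} from Section~\ref{sec:proof}.

\paragraph{A pointwise lower bound in dimension three.} The first application improves Simon's bound $c|x|^{-2}$, and removes the assumption from the bound $\eta\le1/2$ of \cite{DCP}.

\begin{Thm}\label{thm:pointwise}
Let $d=3$ and $\beta=\beta_c$. For all $|x|\ge2$,
\begin{equation}
G(0,x)\ge\frac{c}{|x|^{3/2}\sqrt{\log|x|}}.
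\end{equation}
\end{Thm}

\begin{proof}
By \cite[Theorem~1.3]{DCP}, for $n$ large enough,
\[
G(n)\Big(\chi_{4n}+n\sum_{0\le k\le4n}(k+2)G(0,k\e_1)\Big)\ge c.
\]
Theorem~\ref{thm:regular} gives $\chi_{4n}\le Cn^3G(n)$, and $k^2G(k)\le Cn^2G(n)$ for $1\le k\le4n$. Hence the bracket is at most $Cn^3G(n)\log n$. The MMS inequalities conclude the proof.
\end{proof}

\paragraph{A Harnack inequality.} Since Theorem~\ref{thm:simon} holds in subgraphs, the regularity extends to domains of any shape.

\begin{Thm}\label{thm:harnack}
Let $d\ge3$ and $\beta=\beta_c$. There exists $\kappa'>0$ such that, if $r\ge1$ is an integer, $H$ is a finite subgraph containing all edges of $\Lambda_{\kappa'r}$, and $b\notin\Lambda_{\kappa'r}$, then
\begin{equation}
\max_{x\in\Lambda_r}G_H(x,b)\le C\min_{x\in\Lambda_r}G_H(x,b).
\end{equation}
\end{Thm}

\begin{proof}
Let $S:=\{y:|y|=(\kappa+8)r\}$, and let $Y$ be the set of points within distance $3r$ of $S$. Set $h:=G_H(\cdot,b)$ and $m:=r^{-d}\sum_{y\in Y}h(y)$, and fix $x\in\Lambda_r$. Theorem~\ref{thm:simon}, applied to the pair $(b,x)$, and \eqref{eq:upper} give $h(x)\le Cm$.

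Conversely, Theorem~\ref{thm:regular}, Lemma~\ref{lem:finite} and \eqref{eq:upper} show that $G_H(x,y)\asymp\Gb(r)$ for $y\in Y$, provided that $\kappa'$ is large enough. Let $f:=\one_Y/\chi_r$. By \eqref{eq:sliding}, $G_Hf\le C$ on $Y$. Hence $G_H(fh)(x)\ge cm$ and $G_H(fG_H(fh))(x)\le Cm$. Inequality \eqref{eq:second} then gives $h(x)\ge cm$.
\end{proof}

\paragraph{The correlation length.} For $p>0$ and $\beta<\beta_c$, let $\xi_p:=\big(\chi^{-1}\sum_x|x|^pG(0,x)\big)^{1/p}$. It was shown in \cite{DCP} that $\xi$ and $\xi_p$ have the same exponent when $d\ge4$.

\begin{Prop}\label{prop:lengths}
Let $d\ge3$ and $p>0$. For $\beta<\beta_c$ close enough to $\beta_c$, one has $\chi\asymp\chi_\xi\asymp\xi^dG(\xi)$ and $c_p\,\xi\le\xi_p\le C_p\,\xi$.
\end{Prop}

\begin{proof}
Let $s(n):=\sum_{x:x_1=n}G(0,x)$. The spectral representation \cite[Proposition~5.3]{ADC} gives $s(n+k)\le e^{-k/\xi}s(n)$ for $n,k\ge0$. Summing over $n$ and over the $2d$ directions,
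\[
\chi-\chi_k\le2d\,e^{-k/\xi}\chi.
\]
This implies $\xi_p\le C_p\xi$. With \eqref{eq:sliding}, it also implies $\chi\le C(1+\xi)^2$, so that $\xi\to\infty$ as $\beta\nearrow\beta_c$, and $\chi\le C\chi_\xi$. By Theorem~\ref{thm:regular}, $G(0,x)\asymp\Gb(\xi)$ for $\xi/2\le|x|\le\xi$. These points carry a fraction at least $c$ of $\chi$, and the remaining claims follow.
\end{proof}

In dimension three, the Aizenman--Graham inequality \cite{AG} and the infrared bound give $\chi\le C(\beta_c-\beta)^{-2}$, and Simon's inequality then gives $\nu\le2$. We halve this bound: up to logarithms, the correlation length diverges no faster than in the planar model.

\begin{Thm}\label{thm:nu}
Let $d=3$. For $\beta<\beta_c$ close enough to $\beta_c$,
\begin{equation}
\xi(\beta)\le C\,\frac{\log^2(\beta_c-\beta)}{\beta_c-\beta}.
\end{equation}
\end{Thm}

\begin{proof}
Let $B:=\sum_xG(0,x)^2$. By Theorem~\ref{thm:regular} and Proposition~\ref{prop:lengths}, $k^2G(k)\le C\chi/\xi$ for $1\le k\le\xi$. The infrared bound gives $G(k)\le C/k$. Therefore
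\[
B\le1+C\sum_{1\le k\le\xi}k^2G(k)^2+G(\xi)\,\chi\le C\,\frac{\chi\log\xi}{\xi}.
\]
The Aizenman--Graham inequality \cite{AG} (see also \cite[Section~2]{KS}) implies that $\mathrm d\chi/\mathrm d\beta\ge c\chi^2/B$ as soon as $\chi\ge CB$. Close to $\beta_c$ this condition holds, and so $\mathrm d\log\chi/\mathrm d\beta\ge c\,\xi/\log\xi$.

For $\beta'\in[\beta,\beta_c)$, we have $\xi(\beta')\ge\max\{\xi(\beta),c\sqrt{\chi(\beta')}\}$. Changing variables to $s=\chi(\beta')$ and writing $\xi=\xi(\beta)$, we find
\[
\beta_c-\beta\le C\int_1^{\xi^2}\frac{\log\xi}{\xi}\,\frac{\mathrm ds}{s}+C\int_{\xi^2}^\infty\frac{\log s}{\sqrt s}\,\frac{\mathrm ds}{s}\le C\,\frac{\log^2\xi}{\xi}.\qedhere
\]
\end{proof}

\paragraph{Crossing probabilities of the FK-Ising model.} Let $\phi_D$ be the critical FK-Ising measure on $D$ with free boundary conditions \cite{Gri}, and let $\phi$ be its infinite-volume limit. In the plane, crossings of long boxes are built by gluing paths that must intersect. This is not available in higher dimension, and the Harnack inequality takes its place.

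\begin{Thm}\label{thm:fk}
Let $d\ge3$. For every integer $k\ge1$ there exists $c_k>0$ such that, for all $n\ge1$ and $D:=[-n,(k+1)n]\times[-n,n]^{d-1}$,
\begin{equation}\label{eq:crossing}
\phi_D\big[\{x_1=0\}\lr\{x_1=kn\}\big]\ge c_k.
\end{equation}
Moreover, $\phi[0\lr\partial\Lambda_n]\ge c\sqrt{G(n)}$. When $d=3$ and $n\ge2$, this is at least $c\,n^{-3/4}(\log n)^{-1/4}$.
\end{Thm}

For $d=3$, the previous lower bounds on the one-arm probability were $c/n$ with wired boundary conditions \cite{Tas,vEGPS}, and $n^{-5/4+o(1)}$ for $\phi$ under the assumption that $\eta$ exists \cite{vEGPS}. Polynomial upper bounds were recently obtained by Pei \cite{Pei}.

\begin{proof}
Both claims follow from the second moment method. By the Edwards--Sokal coupling, the probability that $x\lr y$ and $x'\lr y'$ is at most the expectation of $\sigma_x\sigma_y\sigma_{x'}\sigma_{y'}$. Lebowitz' inequality \cite{Leb} thus shows that, under $\phi_D$ or $\phi$, the number $N_\Lambda$ of connected pairs in a finite set $\Lambda$ satisfies
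\begin{equation}\label{eq:leb}
\mathbb E[N_\Lambda^2]\le3\Big(\sum_{x,y\in\Lambda}G(x,y)\Big)^2.
\end{equation}

To prove \eqref{eq:crossing}, we may assume that $n$ is large. Let $U$ and $U'$ be the boxes of radius $n/4$ centred at $-\frac n2\e_1$ and $(k+\frac12)n\e_1$. Fix $y\in U'$ and let $s:=\lfloor\varepsilon n\rfloor$. If $\varepsilon=\varepsilon(d)$ is small enough, Lemma~\ref{lem:finite} and \eqref{eq:ratio} give
\[
G_D(y-s\e_1,y)\ge G(s)-2d\,G(n/4)\ge c\,\Gb(n).
\]
The point $y-s\e_1$ can be joined to any $x\in U$ by a chain of at most $Ck$ overlapping boxes of radius $\lfloor s/(2\kappa')\rfloor$, whose $\kappa'$-fold enlargements lie in $D\setminus\{y\}$. Theorem~\ref{thm:harnack} then gives $G_D(x,y)\ge c_k\Gb(n)$. The number of connected pairs in $U\times U'$ therefore has mean at least $c_kn^d\chi_n$. By \eqref{eq:leb} and \eqref{eq:sliding}, its second moment is at most $C_k(n^d\chi_n)^2$. This proves \eqref{eq:crossing}.

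Next, let $Y$ be the number of sites of $\Lambda_{2n}\setminus\Lambda_n$ connected to $0$. Theorem~\ref{thm:regular} gives $\phi[Y]\ge c\chi_n$. Summing over the clusters $\mathcal K$, and using translation invariance and \eqref{eq:leb},
\[
\phi[Y^2]\le Cn^{-d}\,\phi\Big[\sum_{\mathcal K}|\mathcal K\cap\Lambda_{3n}|^3\Big]\le Cn^{-d}\,\phi\big[N_{\Lambda_{3n}}^{3/2}\big]\le Cn^{-d}(n^d\chi_n)^{3/2}.
\]
Hence $\phi[Y>0]\ge c\,\Gb(n)^{1/2}$. The last claim follows from Theorem~\ref{thm:pointwise}.
\end{proof}

\begin{Rem}
We do not prove that $\eta$ or $\nu$ exists. We also do not prove that crossing probabilities stay away from $1$ in dimension three, which would be a form of hyperscaling. Unlike \cite{DCP}, we do not treat the $\varphi^4$ model.
\end{Rem}

\section{Proof of Theorem~\ref{thm:simon}}\label{sec:proof}

In this section, $H$ is a finite subgraph of $\Z^d$. We view $G_H$ as an operator, by setting $(G_Hf)(x):=\sum_yG_H(x,y)f(y)$.

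\subsection{The random current representation}

We recall what we need from \cite{GHS,Aiz}. A current on $H$ is a function $\n:E(H)\to\{0,1,2,\dots\}$. Its weight is $\prod_e\beta^{\n_e}/\n_e!$, and its sources are the vertices at which the total incident current is odd. Let $Z_H^A$ be the total weight of the currents with source set $A$, and let $Z_H:=Z_H^\emptyset$. We write $xy$ for $\{x\}\Delta\{y\}$, so that $G_H(x,y)=Z_H^{xy}/Z_H$.

Normalising the weights gives a probability measure $\Pc_H^A$. Under $\Pc_H^{A,B}:=\Pc_H^A\otimes\Pc_H^B$, connections refer to the edges on which $\n_1+\n_2>0$, and $\Cl(x)$ is the cluster of $x$. The switching lemma states that, for every event $\mathcal E$ depending on $\n_1+\n_2$,
\begin{equation}\label{eq:switch}
Z_H^AZ_H^B\,\Pc_H^{A,B}[\mathcal E,\ x\lr y]=Z_H^{A\Delta xy}Z_H^{B\Delta xy}\,\Pc_H^{A\Delta xy,B\Delta xy}[\mathcal E,\ x\lr y].
\end{equation}

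For a set of vertices $T$, let $H\setminus T$ be the graph obtained by deleting $T$ and all edges touching it. We set $G_{H\setminus T}(x,y):=0$ if $x$ or $y$ is in $T$. On the event $\{\Cl(z)=T\}$, both currents vanish on the edges leaving $T$, so the weights factorise into a part on $T$ and a part on $H\setminus T$. We call this \emph{conditioning on the cluster of $z$}.

Finally, $Z_H/Z_{H\setminus T}$ is the expectation of $\exp(\beta\sum_{xy\text{ touching }T}\sigma_x\sigma_y)$ in the model where the edges touching $T$ are removed. Griffiths' inequality therefore gives
\begin{equation}\label{eq:griffiths}
\frac{Z_{H\setminus T}}{Z_H}\le\frac{Z_{H'\setminus T}}{Z_{H'}}\qquad\text{for }H'\subset H.
\end{equation}

The next lemma is essentially \cite[Proposition~A.3]{ADC}. We include the proof because we need it on arbitrary subgraphs.

\begin{Lem}\label{lem:moments}
If $G_H(u,y)>0$, then for every $z$,
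\begin{equation}\label{eq:first}
\Pc_H^{uy,\emptyset}[z\in\Cl(u)]=\frac{G_H(u,z)G_H(z,y)}{G_H(u,y)}=\Ec_H^{\emptyset,\emptyset}\Big[1-\frac{G_{H\setminus\Cl(z)}(u,y)}{G_H(u,y)}\Big].
\end{equation}
Moreover, if $f,\varphi\ge0$ and $h=G_H\varphi$, then for every $u$,
\begin{equation}\label{eq:second}
\big(G_H(fh)(u)\big)^2\le2\,h(u)\;G_H\big(f\,G_H(fh)\big)(u).
\end{equation}
\end{Lem}

\begin{proof}
The first equality in \eqref{eq:first} follows from \eqref{eq:switch}. The second follows by conditioning on the cluster of $z$.

Let $\alpha:=G_{H\setminus\Cl(z)}(u,x)/G_H(u,x)$ and $\alpha':=G_{H\setminus\Cl(z)}(x,y)/G_H(x,y)$. The same conditioning gives $\Pc_H^{ux,xy}[z\in\Cl(x)]=\Ec_H^{\emptyset,\emptyset}[1-\alpha\alpha']$. Since $1-\alpha\alpha'\le(1-\alpha)+(1-\alpha')$, we obtain from \eqref{eq:switch} and \eqref{eq:first} that
\[
G_H(u,y)\,\Pc_H^{uy,\emptyset}[x,z\in\Cl(u)]\le G_H(u,x)G_H(x,z)G_H(z,y)+G_H(u,z)G_H(z,x)G_H(x,y).
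\]
If $h(u)=0$, both sides of \eqref{eq:second} vanish. Otherwise, choose $y$ with probability $\varphi(y)G_H(u,y)/h(u)$, and sample $\Pc_H^{uy,\emptyset}$. The variable $\sum_{x\in\Cl(u)}f(x)$ has mean $G_H(fh)(u)/h(u)$, and second moment at most $2G_H(fG_H(fh))(u)/h(u)$. Now apply the Cauchy--Schwarz inequality.
\end{proof}

We also need to compare finite and infinite volume. We use the reflected currents of \cite{ADTW,DCP}, which serve a similar purpose in \cite{vEGPS}.

\begin{Lem}\label{lem:finite}
For every integer $n\ge1$ and all $y,z\in\Lambda_{n/2}$, one has $G_{\Lambda_n}(y,z)\ge G(y,z)-2d\,G(n)$.
\end{Lem}

\begin{proof}
Let $\mathbb H$ be one of the $2d$ hyperplanes $\{x_j=\pm n\}$, and let $\mathcal R$ be the reflection through it. Let $\mathcal E_{\mathbb H}$ be the event that $y$ is connected to $\mathbb H$ inside $\Lambda_n$ by a single current. If $\Lambda\supset\Lambda_n$ is finite and symmetric under $\mathcal R$, the switching principle for reflected currents \cite[Lemma~2.3]{DCP} gives
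\[
G_\Lambda(y,z)\,\Pc_\Lambda^{yz}[\mathcal E_{\mathbb H}]\le G_\Lambda(\mathcal Ry,z)\le G(n).
\]
If none of the events $\mathcal E_{\mathbb H}$ occurs, the cluster of $y$ is contained in $\Lambda_{n-1}$. Conditioning on this cluster and using \eqref{eq:griffiths}, we get $G_\Lambda(y,z)\,\Pc_\Lambda^{yz}[\bigcap_{\mathbb H}\mathcal E_{\mathbb H}^c]\le G_{\Lambda_n}(y,z)$. All these events are local, and $\Pc_\Lambda^{yz}$ converges as $\Lambda\nearrow\Z^d$ \cite{ADCS}. We conclude by a union bound.
\end{proof}

\subsection{Exploring the backbone}

We use a variant of the backbone exploration of \cite{Aiz,AF} which does not depend on the endpoint. Fix a vertex $a$ and an ordering of the edges, and consider a current $\n$ with sources $ay$.

A \emph{tip} starts at $a$. At each step, we reveal $\n_e$ for the first unrevealed edge $e$ at the tip. The tip moves across $e$ if $\n_e$ is odd, and stays in place otherwise. The exploration halts when the tip has no unrevealed edge left. By parity, the tip is then at $y$.

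A \emph{state} $\omega$ is a sequence of revealed values. We write $\omega_t$ for the state after $t$ steps, and $\omega_\infty$ for the final state. To a state $\omega$ we associate:
\begin{itemize}
\item the position $u_\omega$ of the tip, and the set $\Gamma_\omega$ of its positions so far;
\item the union $V_\omega$ of $\Gamma_\omega$ and the endpoints of the revealed edges with $\n_e>0$;
\item the graph $H_\omega$ obtained from $H$ by deleting the revealed edges, and $G_\omega:=G_{H_\omega}$;
\item the weight $\rho(\omega):=\frac{Z_{H_\omega}}{Z_H}\prod_{e\text{ revealed}}\beta^{\n_e}/\n_e!$.
\end{itemize}
The \emph{backbone} is $\Gamma:=\Gamma_{\omega_\infty}$. Every revealed edge touches $\Gamma_\omega$, and $V_\omega$ is connected to $a$ in $\n$.

Under $\Pc_H^{ay}$, the state $\omega$ is reached with probability $\rho(\omega)G_\omega(u_\omega,y)/G_H(a,y)$. Conditionally on this, the rest of the current has law $\Pc_{H_\omega}^{u_\omega y}$, and the rest of the exploration is the exploration of $H_\omega$ started from $u_\omega$.

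For $\varphi\ge0$, define the finite measure
\[
\Mc^\varphi:=\sum_y\varphi(y)\,G_H(a,y)\,\Pc_H^{ay,\emptyset},
\]
under which we explore the first current. Its total mass is $(G_H\varphi)(a)$, and for every state $\omega$,
\begin{equation}\label{eq:state}
\Mc^\varphi[\omega\text{ is reached}]=\rho(\omega)\,(G_\omega\varphi)(u_\omega).
\end{equation}
The weight $\rho$ does not depend on $\varphi$. This is what allows us to compare different endpoints.

We need two estimates. The first one bounds the screening caused by the backbone.

\begin{Lem}\label{lem:screen}
For all vertices $a,b,x,y$,
\[
G_H(a,b)\,\Ec_H^{ab}\big[G_H(y,x)-G_{\omega_\infty}(y,x)\big]\le G_H(a,x)\,G_H(y,b).
\]
\end{Lem}

\begin{proof}
We may assume that $G_H(a,b)$ and $G_H(y,x)$ are positive. Every revealed edge touches $\Cl(a)$. Conditioning on this cluster gives
\[
G_H(y,x)\,\Pc_H^{ab,yx}[y\notin\Cl(a)]=\Ec_H^{ab,\emptyset}\big[G_{H\setminus\Cl(a)}(y,x)\big]\le\Ec_H^{ab}\big[G_{\omega_\infty}(y,x)\big].
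\]
On the other hand, \eqref{eq:switch} gives $G_H(a,b)G_H(y,x)\,\Pc_H^{ab,yx}[y\in\Cl(a)]\le G_H(y,b)G_H(a,x)$.
\end{proof}

The second estimate splits $\Cl(a)$ into a part attached to the past and a part created by the future. The first part does not depend on the endpoint. Let $W_z(\omega)$ be the probability that $z$ is connected to $V_\omega$ in the sum of two independent sourceless currents, one on $H_\omega$ and one on $H$.

\begin{Lem}\label{lem:sandwich}
Let $\omega$ be a state and $u:=u_\omega$.
\begin{enumerate}
\item[(i)] If $G_\omega(u,y)>0$ and $F:=G_\omega(u,z)G_\omega(z,y)/G_\omega(u,y)$, then
\[
\max\{W_z(\omega),F\}\le\Pc_H^{ay,\emptyset}[z\in\Cl(a)\mid\omega]\le W_z(\omega)+F.
\]
\item[(ii)] If $\omega'$ is obtained from $\omega$ by revealing the edge $uu'$, then $W_z(\omega')\le W_z(\omega)+G(z,u')$.
\end{enumerate}
\end{Lem}

\begin{proof}
Let $\mathcal T$ be the family of sets $T\ni z$ that are disjoint from $V_\omega$. No revealed edge has both endpoints in such a set, and the revealed edges that touch it carry no current. Let $w(T)$ be the total weight of the pairs of sourceless currents on the edges of $H$ inside $T$ whose sum connects $T$. Set
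\[
\pi_\omega(T):=w(T)\,\frac{Z_{H_\omega\setminus T}}{Z_{H_\omega}}\,\frac{Z_{H\setminus T}}{Z_H},\qquad\alpha(T):=\frac{G_{H_\omega\setminus T}(u,y)}{G_\omega(u,y)}\in[0,1].
\]
Conditioning on the cluster of $z$ gives
\[
1-W_z(\omega)=\sum_{T\in\mathcal T}\pi_\omega(T),\qquad\Pc_H^{ay,\emptyset}[z\notin\Cl(a)\mid\omega]=\sum_{T\in\mathcal T}\pi_\omega(T)\,\alpha(T).
\]
By \eqref{eq:griffiths}, for $T\in\mathcal T$,
\begin{equation}\label{eq:pi}
\pi_\omega(T)\le w(T)\Big(\frac{Z_{H_\omega\setminus T}}{Z_{H_\omega}}\Big)^2=\Pc_{H_\omega}^{\emptyset,\emptyset}[\Cl(z)=T].
\end{equation}
Together with \eqref{eq:first} on $H_\omega$, this shows that $\sum_{\mathcal T}\pi_\omega\alpha\le1-F$ and $0\le\sum_{\mathcal T}\pi_\omega(1-\alpha)\le F$. This proves (i).

For (ii), note that $V_{\omega'}\subset V_\omega\cup\{u'\}$. If $T\in\mathcal T$ does not contain $u'$, then $\pi_{\omega'}(T)\ge\pi_\omega(T)$ by \eqref{eq:griffiths}. By \eqref{eq:pi} and \eqref{eq:first}, the sets $T\in\mathcal T$ that contain $u'$ have total $\pi_\omega$-weight at most $G_\omega(z,u')^2\le G(z,u')$.
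\end{proof}

\subsection{Proof of the theorem}

Theorem~\ref{thm:simon} follows from a bound on the probability that the backbone visits a box.

\begin{Prop}\label{prop:hit}
Let $d\ge3$. There exist $\kappa_0,A>0$ such that the following holds for all $\beta\in[\beta_c/2,\beta_c]$ and all integers $r\ge1$. If $H$ contains all edges of $\Lambda_{\kappa_0r}(x)$ and $b\notin\Lambda_{\kappa_0r}(x)$, then for every $a$ and every ordering of the edges,
\begin{equation}\label{eq:hit}
G_H(a,b)\,\Pc_H^{ab}[\Gamma\cap\Lambda_r(x)\ne\emptyset]\le\frac{A}{\chi_r}\sum_{y\in\Lambda_{2r}(x)}G_H(a,y)\max_{z\in\Lambda_{2r}(x)}G_H(z,b).
\end{equation}
\end{Prop}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:simon}}]
Take $\kappa:=\kappa_0+1$, and assume first that $H$ is finite. Tile $\Z^d$ with boxes of radius $r$. The backbone meets $S$, so it visits one of the tiles that meet $S$. Sum \eqref{eq:hit} over these tiles, noting that each point lies in at most $3^d$ of the doubled tiles. The case $H=\Z^d$ follows by taking a limit.
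\end{proof}

\begin{proof}[Proof of Proposition~\textup{\ref{prop:hit}}]
Fix $\beta$, and let $A(r)$ be the best constant in \eqref{eq:hit} at scale $r$. Since $\Gamma\subset\Cl(a)$, a union bound and \eqref{eq:first} give $A(r)\le\chi_r\le|\Lambda_r|$. It is therefore enough to find $K$ and $C_K$, depending only on $d$, such that
\begin{equation}\label{eq:recursion}
A(R)\le\tfrac12\max_{r\le R/K}A(r)+C_K\qquad\text{for all }R\ge K^3.
\end{equation}
We choose a small constant $c_1$, then $\kappa_0$, and finally $K$. Apart from $C_K$, the constants below do not depend on $K$.

\medskip\noindent\emph{Step 1: choice of the constants.} Call an integer $r\ge1$ \emph{good} if $G(4dr)\ge2c_1\Gb(r)$. If $r$ is not good, then $\chi_{8dr}-\chi_{4dr}\le|\Lambda_{8dr}|\,G(4dr)\le Cc_1\chi_r$. We fix $c_1$ so that
\begin{equation}\label{eq:bad}
\chi_{8dr}\le2^{1/4}\chi_{4dr}\qquad\text{whenever $r$ is not good.}
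\end{equation}
By Lemma~\ref{lem:finite} and \eqref{eq:upper}, we have $G_{\Lambda_{\kappa_0r}}(y,z)\ge G(y,z)-C\kappa_0^{2-d}\,\Gb(r)$ for $y,z\in\Lambda_{2r}$, if $\kappa_0\ge4$ is an integer. Using the MMS inequalities and \eqref{eq:sliding}, we can fix $\kappa_0$ and $c_2>0$ such that
\begin{align}
G_{\Lambda_{\kappa_0r}}(y,z)&\ge c_1\Gb(r)&&\text{for $r$ good and }y,z\in\Lambda_{2r},\label{eq:good}\\
\sum_{z\in\Lambda_{R/4}(y)}G_{\Lambda_{\kappa_0R}}(y,z)&\ge c_2\chi_R&&\text{for $R\ge4$ and }y\in\Lambda_{7R/4}.\label{eq:target}
\end{align}

\medskip\noindent\emph{Step 2: notation.} Let $H,a,b$ be as in the statement, at scale $R$ and with $x=0$. Let $v:=\max_{z\in\Lambda_{2R}}G_H(z,b)$, which we may assume to be positive. Set
\[
\mu:=\frac{G_H(a,b)}{v}\,\Pc_H^{ab,\emptyset},\qquad\varphi:=\frac{\one_{\Lambda_{2R}}}{\chi_R},\qquad h:=G_H\varphi,\qquad h_\omega:=G_\omega\varphi.
\]
With $\mathcal E:=\{\Gamma\cap\Lambda_R\ne\emptyset\}$, our task is to bound $\mu[\mathcal E]$ by a multiple of $h(a)$. By \eqref{eq:target} and \eqref{eq:sliding},
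\begin{equation}\label{eq:h}
h\ge c_2\ \text{ on }\Lambda_{7R/4},\qquad h_\omega\le h\le C\ \text{ on }\Lambda_{2R}.
\end{equation}

Given an integer $r\in[R/K^3,R/K]$, let $(x_i)_{i\in I}$ be the points of $(2r+1)\Z^d\cap\Lambda_{3R/2}$. Set
\[
Q_i:=\Lambda_r(x_i),\qquad\varphi_i:=\frac{\one_{\Lambda_{2r}(x_i)}}{\chi_r},\qquad M:=\frac R{24r}.
\]
For $K$ large, $\Lambda_{2r}(x_i)\subset\Lambda_{7R/4}$ and $\Lambda_{\kappa_0r}(x_i)\subset\Lambda_{\kappa_0R}$. On $\mathcal E$, the backbone goes from $\Lambda_R$ to $b$, and so it crosses $\Lambda_{9R/8}\setminus\Lambda_R$. It therefore visits at least $M$ of the boxes $Q_i$ with $|x_i|\le5R/4$.

\medskip\noindent\emph{Step 3: the case where no integer in $[R/K^3,R/K]$ is good.} Take $r:=\lceil R/K^3\rceil$. Applying \eqref{eq:bad} to $r,2r,4r,\dots$ up to $R/K$, and then \eqref{eq:sliding}, gives $\chi_R\le CK^{1/2}K^2\chi_r$. By the definition of $A(r)$,
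\[
M\,\mu[\mathcal E]\le\sum_{i\in I}\mu[\Gamma\cap Q_i\ne\emptyset]\le A(r)\sum_{i\in I}(G_H\varphi_i)(a)\le CA(r)\,\frac{\chi_R}{\chi_r}\,h(a).
\]
Since $M\ge cK^3$, we get $A(R)\le CK^{-1/2}A(r)$. This implies \eqref{eq:recursion} for $K$ large.

From now on, $r$ is a good integer in $[R/K^3,R/K]$.

\medskip\noindent\emph{Step 4: stopping the exploration.} Give the box $Q_i$ the weight
\[
w_i:=\exp\Big(-\frac{(|x_i|-5R/4)_+}{\kappa_0r}\Big).
\]
These weights only serve to make the boxes near the boundary of $\Lambda_{3R/2}$ negligible. Let $\tau_1$, $\tau_2$ and $\tau_3$ be the first times at which the current state $\omega$ satisfies, respectively,
\[
\sum_{z\in\Lambda_{2R}}W_z(\omega)\ge\chi_r,\qquad\sum_{y\in\Lambda_{2R}}\big(h(y)-h_\omega(y)\big)\ge c_2r^d,\qquad\sum_{i:\,Q_i\cap\Gamma_\omega\ne\emptyset}w_i\ge M.
\]
Each of them is infinite if its condition never holds. Let $\tau$ be the minimum of these three times and of the halting time. These stopping rules depend only on the state, so they are defined under all the measures that we consider.

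By the lower bound involving $W_z$ in Lemma~\ref{lem:sandwich}(i), and by \eqref{eq:first},
\[
\chi_r\,\mu[\tau_1<\infty]\le\sum_{z\in\Lambda_{2R}}\mu[z\in\Cl(a)]=\sum_{z\in\Lambda_{2R}}\frac{G_H(a,z)G_H(z,b)}{v}\le\chi_R\,h(a).
\]
The function $h_\omega$ decreases along the exploration. Lemma~\ref{lem:screen} thus gives
\[
c_2r^d\,\mu[\tau_2<\infty]\le\sum_{y\in\Lambda_{2R}}\int\big(h(y)-h_{\omega_\infty}(y)\big)\,\mathrm d\mu\le|\Lambda_{2R}|\,h(a).
\]
Since $R/r\le K^3$, we conclude that
\begin{equation}\label{eq:errors}
\mu[\tau_1\wedge\tau_2<\infty]\le C_K\,h(a).
\end{equation}

\medskip\noindent\emph{Step 5: the selected boxes.} Let $t_i$ be the first time at which the tip is in $\Lambda_{\kappa_0r}(x_i)$. Say that $i$ is \emph{selected} if $t_i<\tau$. This event is determined by $\omega_{t_i}$. At time $t_i$, no edge of $\Lambda_{\kappa_0r}(x_i)$ has been revealed. We can therefore apply the definition of $A(r)$ to the graph $H_{\omega_{t_i}}$ and the starting point $u_{\omega_{t_i}}$. With \eqref{eq:state}, this gives
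\[
\mu[i\text{ is selected},\ \Gamma\cap Q_i\ne\emptyset]\le A(r)\,\Mc^{\varphi_i}[i\text{ is selected}].
\]
On $\mathcal E\cap\{\tau_1=\tau_2=\infty\}$, we have $\tau=\tau_3\ge1$, and every box visited by time $\tau$ is selected. Hence
\begin{equation}\label{eq:J}
M\,\mu[\mathcal E,\ \tau_1=\tau_2=\infty]\le A(r)\,J,\qquad\text{where }J:=\sum_{i\in I}w_i\,\Mc^{\varphi_i}[i\text{ is selected}].
\end{equation}
We will prove that
\begin{equation}\label{eq:goal}
J\le CM^{2/d}\,h(a).
\end{equation}

Define the random function $f:=\sum_{i\text{ selected}}w_i\varphi_i$, which is determined by $\omega_\tau$. We first show that
\begin{equation}\label{eq:f}
f\le C/\chi_r\qquad\text{and}\qquad Gf\le CM^{2/d}.
\end{equation}
The first bound holds because the supports of the $\varphi_i$ have bounded overlap.

For the second, let $i$ be selected. Before time $\tau$, the tip has visited a box $\Lambda_r(x')$ with $x'\in(2r+1)\Z^d$ and $|x'-x_i|\le2\kappa_0r$. If $x'=x_j$ for some $j\in I$, then $w_i\le e^2w_j$. Otherwise, $w_i\le e^2e^{-R/(4\kappa_0r)}$. The boxes visited before time $\tau$ have total weight less than $M$, and so
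\[
\sum_{i\text{ selected}}w_i\le CM+C(R/r)^de^{-R/(4\kappa_0r)}\le CM.
\]
Thus $\sum_zf(z)\le CMr^d/\chi_r$. Let $\ell:=rM^{1/d}$, and split $(Gf)(y)$ according to whether $|z-y|\le\ell$ or not. By \eqref{eq:sliding} and \eqref{eq:upper},
\[
(Gf)(y)\le C\,\frac{\chi_\ell}{\chi_r}+C\Big(\frac r\ell\Big)^{d-2}M\le CM^{2/d}.
\]

Next, we show that the selected boxes are not screened: there exists $c_3>0$ such that, if $i$ is selected and $\omega=\omega_{t_i}$, then
\begin{equation}\label{eq:unscreened}
h_\omega\ge c_3\quad\text{on }\Lambda_{2r}(x_i).
\end{equation}
Indeed, since $t_i<\tau_2$, \eqref{eq:h} gives $\sum_{z\in\Lambda_{2r}(x_i)}h_\omega(z)\ge c_2r^d$. Let $y\in\Lambda_{2r}(x_i)$. The graph $H_\omega$ contains $\Lambda_{\kappa_0r}(x_i)$, so \eqref{eq:good} gives $G_\omega(\varphi_ih_\omega)(y)\ge c_1c_2$. By \eqref{eq:h} and \eqref{eq:sliding}, $G_\omega(\varphi_iG_\omega(\varphi_ih_\omega))(y)\le C$. Now \eqref{eq:second}, applied on $H_\omega$, proves \eqref{eq:unscreened}.

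\medskip\noindent\emph{Step 6: proof of \eqref{eq:goal}.} We estimate in two ways the quantity
\[
X:=\int\sum_{z\in\Cl(a)}f(z)\,\mathrm d\Mc^\varphi.
\]
Summing Lemma~\ref{lem:sandwich}(i) over the endpoint $y$ shows that, for every state $\omega$ with tip $u$,
\begin{equation}\label{eq:summed}
\rho(\omega)\,G_\omega(u,z)h_\omega(z)\le\Mc^\varphi[\omega\text{ is reached},\ z\in\Cl(a)]\le\rho(\omega)\big(h_\omega(u)W_z(\omega)+G_\omega(u,z)h_\omega(z)\big).
\end{equation}

For each $i$, apply the lower bound in \eqref{eq:summed} to the possible values of $\omega_{t_i}$ for which $i$ is selected. With \eqref{eq:unscreened} and \eqref{eq:state}, this gives
\begin{equation}\label{eq:Xlower}
X\ge c_3\,J.
\end{equation}

Now let $\sum_\tau$ denote a sum over the possible values $\omega$ of $\omega_\tau$, and write $u=u_\omega$. Recall that $f$ is a function of $\omega$. By \eqref{eq:state},
\begin{equation}\label{eq:totals}
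\sum\nolimits_\tau\rho(\omega)\,h_\omega(u)=h(a),\qquad\sum\nolimits_\tau\rho(\omega)\,(G_\omega f)(u)=J.
\end{equation}
The upper bound in \eqref{eq:summed} gives
\begin{equation}\label{eq:Xupper}
X\le\sum\nolimits_\tau\rho(\omega)\,h_\omega(u)\sum_zf(z)W_z(\omega)+\sum\nolimits_\tau\rho(\omega)\,G_\omega(fh_\omega)(u).
\end{equation}

Consider the first term. If $\tau=0$, then $f=0$. Otherwise $\tau-1<\tau_1$, and Lemma~\ref{lem:sandwich}(ii) together with \eqref{eq:f} gives
\[
\sum_zf(z)W_z(\omega_\tau)\le\frac C{\chi_r}\sum_{z\in\Lambda_{2R}}W_z(\omega_{\tau-1})+\max Gf\le CM^{2/d}.
\]
By \eqref{eq:totals}, the first term in \eqref{eq:Xupper} is at most $CM^{2/d}h(a)$.

For the second term, \eqref{eq:h} and \eqref{eq:f} give $G_\omega(fh_\omega)\le CM^{2/d}$ everywhere. Inequality \eqref{eq:second} on $H_\omega$ then yields
\[
\big(G_\omega(fh_\omega)(u)\big)^2\le CM^{2/d}\,h_\omega(u)\,(G_\omega f)(u).
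\]
By the Cauchy--Schwarz inequality and \eqref{eq:totals}, the second term is at most $(CM^{2/d}h(a)J)^{1/2}$. Combining these bounds with \eqref{eq:Xlower},
\[
c_3J\le CM^{2/d}h(a)+\big(CM^{2/d}h(a)\,J\big)^{1/2}.
\]
Since $H$ is finite, $J$ is finite, and \eqref{eq:goal} follows.

\medskip\noindent\emph{Step 7: conclusion.} Putting together \eqref{eq:errors}, \eqref{eq:J} and \eqref{eq:goal}, we obtain
\[
\mu[\mathcal E]\le\big(CM^{2/d-1}A(r)+C_K\big)\,h(a).
\]
We have $M\ge K/24$ and $d\ge3$, so $CM^{2/d-1}\le\frac12$ for $K$ large enough. This proves \eqref{eq:recursion}, and with it the proposition.
\end{proof}

\end{document}
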